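# Partial squares in ZFC and diamond at successors of singular cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $2^\mu=\mu^+$ implies $\diamondsuit(E^{\mu^+}_{\operatorname{cf}\mu})$ for every singular cardinal $\mu$, answering a question of Shelah. The main tool is a new theorem of ZFC: if $\theta$ and $\lambda$ are regular and $\theta^+<\lambda$, then a stationary subset of $E^\lambda_\theta$ carries a partial square sequence that guesses clubs. We also remove all uncountable exceptional cofinalities from Shelah's middle diamond theorem at $\operatorname{cf}(2^\mu)$, and all exceptional cofinalities when $2^\mu$ is regular.

## 1. Introduction

We work in ZFC. Regular cardinals are infinite, $E^\lambda_\kappa=\{\delta<\lambda:\operatorname{cf}\delta=\kappa\}$, and $\sup\emptyset=0$.

### Partial squares

Let $\theta$ and $\lambda$ be regular, with $\theta^+<\lambda$. Two basic theorems of Shelah say that $E^\lambda_\theta$ carries a club-guessing sequence [10, Ch. III] and has a stationary subset in the approachability ideal $I[\lambda]$ [9]. Approachability provides clubs that cohere at their non-accumulation points. A *partial square* requires coherence at accumulation points.

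Partial squares were known to exist when $\lambda$ is the successor of a regular cardinal [8, §4], and when $\lambda=\mu^+$ with $\operatorname{cf}([\mu]^{\le\theta},\subseteq)=\mu$ [3]. Neither result applies when $\mu$ is singular and $\theta\ge\operatorname{cf}\mu$. To my knowledge, even the case $\lambda=\aleph_{\omega+1}$, $\theta=\aleph_1$ was open.

**Theorem A.** *Let $\theta$ be an infinite cardinal and let $\lambda>\theta^+$ be regular. There is a sequence $\langle C_\alpha:\alpha<\lambda\rangle$ such that:*

1. *$C_\alpha\subseteq\alpha$, the set $C_\alpha\cup\{\alpha\}$ is closed, and $\operatorname{otp}C_\alpha\le\theta$;*
2. *if $\beta\in C_\alpha$, then $C_\beta=C_\alpha\cap\beta$;*
3. *for every club $D\subseteq\lambda$ there is $\gamma$ with $\operatorname{otp}C_\gamma=\theta$ and $C_\gamma\subseteq D$.*

By (1), $C_\alpha$ is club in $\alpha$ whenever its order type is a nonzero limit ordinal. Thus $\{\gamma:\operatorname{otp}C_\gamma=\theta\}$ is stationary and carries a partial square. The hypothesis $\lambda>\theta^+$ cannot be weakened to $\lambda>\theta$: in Mitchell's model [5], no stationary subset of $E^{\omega_2}_{\omega_1}$ is even in $I[\omega_2]$.

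### Diamond

Shelah [14] proved that, for uncountable $\mu$, the equality $2^\mu=\mu^+$ implies $\diamondsuit(S)$ for every stationary $S\subseteq\mu^+$ disjoint from $E^{\mu^+}_{\operatorname{cf}\mu}$. For regular $\mu$, diamond on $E^{\mu^+}_\mu$ can fail under GCH. For singular $\mu$ the following problem remained.

> Does $2^\mu=\mu^+$ imply $\diamondsuit(E^{\mu^+}_{\operatorname{cf}\mu})$?

Shelah raises this for strong limit $\mu$ of uncountable cofinality in [13, §3]. The general problem is Question 1 of Rinot's survey [7].

Positive answers were known under additional hypotheses:

- for strong limit $\mu$ satisfying weak square $\square^*_\mu$ (Shelah; see [7]);
- under $\square^*_\mu$ alone (Zeman [16]);
- under the weaker stationary approachability property, or certain reflection principles below $\mu$ (Rinot [6]).

In the other direction, Gitik and Rinot [4] showed that diamond can fail on a subset of $E^{\aleph_{\omega+1}}_\omega$ that reflects stationarily often, while $2^{\aleph_\omega}=\aleph_{\omega+1}$.

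We show that the answer is positive in ZFC.

**Theorem B.** *If $\mu$ is singular and $2^\mu=\mu^+$, then $\diamondsuit(E^{\mu^+}_{\operatorname{cf}\mu})$ holds. More generally, let $\theta$ be regular with $\operatorname{cf}\mu<\theta<\mu$. Then $\diamondsuit(S)$ holds for every $S\subseteq\mu^+$ such that $S\cap\gamma$ is stationary in $\gamma$ for all $\gamma\in E^{\mu^+}_\theta$.*

Together with [14], this gives, for every cardinal $\mu$ and every regular $\kappa<\mu$,
$$2^\mu=\mu^+\iff\diamondsuit(E^{\mu^+}_\kappa).$$
In particular, GCH implies $\diamondsuit(E^{\aleph_{\omega+1}}_\omega)$.

### The middle diamond

The main application in [13], improving [12], is that the middle diamond holds at $\operatorname{cf}(2^\mu)$ on cofinality $\kappa$ for all but finitely many regular $\kappa$ with $\beth_\omega(\kappa)\le\mu$. The method always excludes $\aleph_0$, and it guarantees no particular uncountable $\kappa$. In [13, §3] Shelah raises the problem of reducing the exceptional set to $\{\aleph_0\}$. His recent preprint [15] treats every $\kappa$ for a restricted class of colourings, the continuous ones. We treat arbitrary colourings.

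A *coherent $\kappa$-ladder system on $\lambda$* is a sequence $\langle L_\delta:\delta\in S\rangle$ such that $S\subseteq E^\lambda_\kappa$ is stationary, each $L_\delta$ is a club in $\delta$ of order type $\kappa$, and $\alpha\in L_\delta\cap L_{\delta'}$ implies $L_\delta\cap\alpha=L_{\delta'}\cap\alpha$.

**Theorem C.** *Let $\kappa$ be regular and $\mu\ge\beth_\omega(\kappa)$. Assume that $\kappa$ is uncountable or that $2^\mu$ is regular. Let $\lambda=\operatorname{cf}(2^\mu)$, or let $\lambda$ be any regular cardinal greater than $\operatorname{cf}(2^\mu)^+$. Then there is a coherent $\kappa$-ladder system $\langle L_\delta:\delta\in S\rangle$ on $\lambda$ with the following property.*

*Suppose that $\partial$ is an infinite cardinal with $\beth_\omega(\partial)\le\mu$, and that $F_\delta:{}^{L_\delta}(2^\mu)\to\partial$ for $\delta\in S$. Then there is $c:S\to\partial$ such that, for every $f:\lambda\to2^\mu$ and every club $D\subseteq\lambda$, some $\delta\in S$ satisfies*
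$$L_\delta\subseteq D\quad\text{and}\quad F_\delta(f\restriction L_\delta)=c(\delta).$$

At regular cardinals, the guessing principles of [13, §3] hold with no exceptional cofinalities.

**Theorem D.** *Let $\kappa$ and $\lambda>\beth_\omega(\kappa)$ be regular.*

1. *If $\lambda^{<\beth_\omega(\kappa)}=\lambda$, then $\mathrm{Ps}_1(\lambda,\kappa)$ holds. That is, there are a coherent $\kappa$-ladder system on $\lambda$ and sets $\mathcal W_\delta$ of size $<\lambda$ such that every $f:\lambda\to\lambda$ satisfies $f\restriction L_\delta\in\mathcal W_\delta$ for stationarily many $\delta$.*
2. *If $\lambda^{<\lambda}=\lambda$, then $(D\ell)_{E^\lambda_\kappa}$ holds. That is, there are $\mathcal P_\delta\subseteq\mathcal P(\delta)$ of size $<\lambda$ such that every $Z\subseteq\lambda$ satisfies $Z\cap\delta\in\mathcal P_\delta$ for stationarily many $\delta\in E^\lambda_\kappa$.*

The proofs of Theorems A and B use only elementary facts about clubs. Theorems C and D also use the revised GCH theorem and basic pcf theory.

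## 2. Proof of Theorem A

We use Shelah's method of collecting counterexamples, and his operation $\beta\mapsto\sup(E\cap\beta)$, from [10, Ch. III]. The additional idea is to intersect $\theta^+$ counterexample clubs and examine the *first* $\theta+1$ points of the intersection. Each of these points turns out to be reachable from every later one by finitely many operations.

Say that a sequence $\vec a=\langle a_\alpha:\alpha<\lambda\rangle$ *captures* a set $c\subseteq\lambda$ if $a_\alpha=c\cap\alpha$ for every $\alpha\in c$.

**Lemma 2.1.** *There is a sequence $\vec a$ such that every club of $\lambda$ contains a closed set of order type $\theta+1$ captured by $\vec a$.*

*Proof.* Put $\rho=\theta^+$. For each nonzero $\beta<\lambda$ with $\operatorname{cf}\beta\le\rho$, including successor ordinals, fix $e_\beta:\rho\to\beta$ with cofinal range. For all other $\beta<\lambda$, let $e_\beta$ be constantly $0$.

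For $s:\lambda\to\lambda$, $i\le\rho$ and $\alpha<\lambda$, let $H(s,i,\alpha)$ be the closure of $\{\alpha\}$ under $s$ and under the maps $\beta\mapsto e_\beta(j)$ for $j<i$. Every element of this set is obtained from $\alpha$ by finitely many operations. Hence:

- $|H(s,i,\alpha)|\le\theta$ when $i<\rho$;
- $H(s,\rho,\alpha)$ is the increasing union of the sets $H(s,i,\alpha)$ for $i<\rho$;
- if $s'$ agrees with $s$ on $H(s,i,\alpha)$, then $H(s',i,\alpha)=H(s,i,\alpha)$.

For a club $E\subseteq\lambda$ let $s_E(\beta)=\sup(E\cap\beta)$. For $i<\rho$ define a sequence $\vec a^{\,E,i}$ by
$$a^{E,i}_\alpha=E\cap\alpha\cap H(s_E,i,\alpha).$$

Suppose that none of these sequences is as required. For each pair $(E,i)$ choose a club $D(E,i)$ containing no closed set of order type $\theta+1$ captured by $\vec a^{\,E,i}$. Define a decreasing sequence of clubs $\langle E_\zeta:\zeta\le\rho\rangle$ by
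$$E_0=\lambda,\qquad E_{\zeta+1}=E_\zeta\cap\bigcap_{i<\rho}D(E_\zeta,i),$$
taking intersections at limit stages. These sets are clubs because $\rho<\lambda$.

Let $c$ consist of the first $\theta+1$ elements of $E_\rho$. It is a closed set. For each $\beta<\lambda$, the sequence $\langle s_{E_\zeta}(\beta):\zeta<\rho\rangle$ is non-increasing. Let $s(\beta)$ be its eventual value.

**Claim.** *If $\varepsilon<\alpha$ are in $c$, then $\varepsilon\in H(s,\rho,\alpha)$.*

Write $H=H(s,\rho,\alpha)$ and let $\beta=\min(H\setminus\varepsilon)$, so that $\beta\le\alpha$. Suppose that $\beta>\varepsilon$.

If $\operatorname{cf}\beta\le\rho$, then some $e_\beta(j)$ lies in $H\cap[\varepsilon,\beta)$, contradicting the minimality of $\beta$. Hence $\operatorname{cf}\beta>\rho$.

Since $\varepsilon\in E_\zeta\cap\beta$ for all $\zeta$, we have $\varepsilon\le s(\beta)\le\beta$. Since $s(\beta)\in H$, minimality gives $s(\beta)=\beta$. Thus $E_\zeta\cap\beta$ is club in $\beta$ for every $\zeta<\rho$. As $\operatorname{cf}\beta>\rho$, the intersection $E_\rho\cap\beta$ is also club in $\beta$, so it has more than $\rho$ elements. But $E_\rho\cap\beta\subseteq c$ and $|c|=\theta$. This proves the claim.

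There are only $\theta$ pairs from $c$. We may therefore fix $i<\rho$ such that
$$c\cap\alpha\subseteq H(s,i,\alpha)\quad\text{for all }\alpha\in c.$$
The set $Y=\bigcup_{\alpha\in c}H(s,i,\alpha)$ has size at most $\theta$. Since $\rho=\theta^+$ is regular, there is $\zeta<\rho$ such that
$$s_{E_\zeta}\restriction Y=s\restriction Y\qquad\text{and}\qquad E_\zeta\cap Y=E_\rho\cap Y.$$
For every $\alpha\in c$ we obtain
$$a^{E_\zeta,i}_\alpha=E_\zeta\cap\alpha\cap H(s,i,\alpha)=E_\rho\cap\alpha\cap H(s,i,\alpha)=c\cap\alpha .$$
So $\vec a^{\,E_\zeta,i}$ captures $c$. But $c\subseteq E_{\zeta+1}\subseteq D(E_\zeta,i)$, a contradiction. ∎

To finish the proof of Theorem A, take $\vec a$ from the lemma. Call $\alpha$ *good* if it belongs to a closed set of order type $\theta+1$ captured by $\vec a$. Put $C_\alpha=a_\alpha$ for good $\alpha$, and $C_\alpha=\emptyset$ otherwise.

If $c$ witnesses that $\alpha$ is good, then every $\beta\in c$ is good and satisfies $C_\beta=c\cap\beta$. This gives (1) and (2). For (3), take a captured closed set $c\subseteq D$ of order type $\theta+1$ and let $\gamma=\max c$. ∎

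## 3. Proof of Theorem B

Let $\mu$ be singular, $\kappa=\operatorname{cf}\mu$ and $\lambda=\mu^+$. Let $\theta$ and $S$ be as in the second sentence of Theorem B. The first sentence is the case $\theta=\kappa^+$ and $S=E^\lambda_\kappa$.

Since $\theta^+<\lambda$, we may fix $\langle C_\alpha:\alpha<\lambda\rangle$ as in Theorem A. Fix an increasing sequence $\langle\mu_i:i<\kappa\rangle$ of cardinals cofinal in $\mu$, with $\mu_0\ge\theta$. Write each $\beta<\lambda$ as an increasing union $\bigcup_{i<\kappa}B_{\beta,i}$ with $|B_{\beta,i}|\le\mu_i$. Put
$$A_{\delta,i}=\bigcup_{\beta\in C_\delta}B_{\beta,i}.$$
Then $|A_{\delta,i}|\le\mu_i$.

The next lemma needs no assumption on cardinal arithmetic.

**Lemma 3.1.** *For every $g:\lambda\to\lambda$ and every club $D\subseteq\lambda$, there are $i<\kappa$ and a limit ordinal $\delta\in S\cap D$ such that $\{\alpha\in C_\delta:g(\alpha)\in A_{\delta,i}\}$ is cofinal in $\delta$.*

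*Proof.* We may assume that every member of $D$ is closed under $g$. Choose $\gamma$ such that $C_\gamma\subseteq D$ has order type $\theta$, and enumerate $C_\gamma$ increasingly as $\langle c_\xi:\xi<\theta\rangle$.

Since $g(c_\xi)<c_{\xi+1}$, there is $i_\xi<\kappa$ with $g(c_\xi)\in B_{c_{\xi+1},i_\xi}$. As $\theta>\kappa$ is regular, for some $i$ the set $T=\{c_\xi:i_\xi=i\}$ is cofinal in $\gamma$.

The limit points of $T$ below $\gamma$ form a club of $\gamma$ contained in $C_\gamma$. Choose such a point $\delta\in S$. Then $\delta\in D$ and $C_\delta=C_\gamma\cap\delta$. For each $c_\xi\in T\cap\delta$ we have $c_{\xi+1}\in C_\delta$, so $g(c_\xi)\in A_{\delta,i}$. ∎

The passage from such a hitting property to diamond is Shelah's argument [14], as isolated by Rinot [6]. We include it for completeness.

Assume $2^\mu=\lambda$, and suppose that $\diamondsuit(S)$ fails. Let
$$I=\{(i,\tau):i<\kappa,\ \tau<\mu_i^+\},$$
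so that $|I|=\mu$. Let $\langle X^\beta:\beta<\lambda\rangle$ enumerate $\bigcup_{\alpha<\lambda}{}^I\mathcal P(\alpha)$, and write $X^\beta=\langle X^\beta_t:t\in I\rangle$.

For each $i<\kappa$ we choose sets $Y_{i,\tau}\subseteq\lambda$ and clubs $D_{i,\tau}$ by recursion on $\tau<\mu_i^+$. At stage $\tau$, for $\delta\in S$ put
$$V^\delta_{i,\tau}=\{(\alpha,\beta)\in C_\delta\times A_{\delta,i}:\ X^\beta_{i,\tau'}=Y_{i,\tau'}\cap\alpha\text{ for all }\tau'<\tau\},$$
$$G^\delta_{i,\tau}=\bigcup\{X^\beta_{i,\tau}\cap\alpha:(\alpha,\beta)\in V^\delta_{i,\tau}\}.$$
The sequence $\langle G^\delta_{i,\tau}:\delta\in S\rangle$ is not a diamond sequence. So we can choose $Y_{i,\tau}$ and $D_{i,\tau}$ such that
$$G^\delta_{i,\tau}\ne Y_{i,\tau}\cap\delta\quad\text{for all }\delta\in S\cap D_{i,\tau}.\tag{3.1}$$

Let $D=\bigcap_{t\in I}D_t$. Choose $g:\lambda\to\lambda$ such that $X^{g(\alpha)}=\langle Y_t\cap\alpha:t\in I\rangle$ for all $\alpha$. Take $i$ and $\delta$ from Lemma 3.1.

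Fix $\tau<\mu_i^+$. For cofinally many $\alpha<\delta$, the pair $(\alpha,g(\alpha))$ belongs to $V^\delta_{i,\tau}$. Hence $G^\delta_{i,\tau}\supseteq Y_{i,\tau}\cap\delta$. By (3.1), some $(\alpha,\beta)\in V^\delta_{i,\tau}$ satisfies $X^\beta_{i,\tau}\cap\alpha\not\subseteq Y_{i,\tau}$. This pair is not in $V^\delta_{i,\tau+1}$.

Thus $\langle V^\delta_{i,\tau}:\tau<\mu_i^+\rangle$ is a strictly decreasing sequence of subsets of $C_\delta\times A_{\delta,i}$. That set has size at most $\mu_i$, a contradiction. ∎

**Remark 3.2.** Theorem A also answers Question 3 of [7]: for every singular $\mu$, Rinot's ideal $I[E^{\mu^+}_{\operatorname{cf}\mu};\mu]$ contains a stationary set.

To see this, let $K_{\alpha,i}$ be the least set that includes $C_\beta\cup B_{\beta,i}$ for $\beta=\alpha$ and for each of its own members $\beta$. For $\beta<\alpha$ put $d(\beta,\alpha)=\min\{i:\beta\in K_{\alpha,i}\}$. We have $|K_{\alpha,i}|\le\mu_i$, and $\beta\in K_{\alpha,i}$ implies $K_{\beta,i}\subseteq K_{\alpha,i}$. So $d$ is normal and subadditive in the sense of [7]. By coherence, $d$ is constantly $0$ on each $[C_\gamma]^2$. Hence $d$ witnesses that $\{\gamma:\operatorname{otp}C_\gamma=\theta\}$ belongs to the ideal.

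## 4. Prediction from the revised GCH

In this section and the next, fix a regular cardinal $\kappa$. Put $\chi_n=\beth_n(\kappa)$ and $\chi=\beth_\omega(\kappa)$. A set is *small* if its size is less than $\chi$. Inequalities between ordinal-valued functions are pointwise unless a filter is indicated. If $b$ is a function with nonzero ordinal values, $\prod b$ is the set of functions $x<b$ with the same domain.

We use the Erdős–Rado theorem, Hajnal's free set theorem, and the following two results of Shelah.

**Fact 4.1** (the revised GCH [11]). *Let $\chi'$ be a singular strong limit cardinal and let $\nu\ge\chi'$ be a cardinal. There are an infinite $\sigma<\chi'$ and a family $\mathcal R\subseteq[\nu]^{<\chi'}$ of size $\nu$, closed under subsets, such that every member of $[\nu]^{<\chi'}$ is a union of at most $\sigma$ members of $\mathcal R$.*

**Fact 4.2** ([10]; see [1, §§3–4]). *Let $\mathfrak a$ be a set of regular cardinals with $|\mathfrak a|<\min\mathfrak a$. Let $\nu$ be an infinite cardinal, and let $\mathcal H\subseteq\prod\mathfrak a$ have size at most $\nu$. There is $y\in\prod\mathfrak a$ such that, for each $h\in\mathcal H$, the product of $\{\tau\in\mathfrak a:y(\tau)\le h(\tau)\}$ has a cofinal subset of size at most $\nu$.*

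Fact 4.2 combines the $\nu^+$-directedness of $\prod\mathfrak a/J_{\le\nu}[\mathfrak a]$ with the equality $\operatorname{cf}(\prod\mathfrak b)=\max\operatorname{pcf}\mathfrak b$.

Let $\Upsilon$ be a cardinal with $\operatorname{cf}\Upsilon>\chi$. There is a single $\sigma_\Upsilon<\chi$ such that every cardinal below $\Upsilon$ is at most some $\nu\in[\chi,\Upsilon)$ for which Fact 4.1 holds with $\chi$ and $\sigma_\Upsilon$. If $\Upsilon$ is a successor, apply the fact to its predecessor. Otherwise use the pigeonhole principle.

Consequently, for each set $X$ with $|X|<\Upsilon$ we may fix a family $\mathcal R(X)$ of small subsets of $X$ such that:

- $\mathcal R(X)$ contains $\emptyset$, is closed under subsets, and has size less than $\Upsilon$;
- every small subset of $X$ is a union of at most $\sigma_\Upsilon$ members of $\mathcal R(X)$.

**Definition 4.3.** A cardinal $\Upsilon$ with $\operatorname{cf}\Upsilon>\chi$ is *predictable* if there are an infinite $\sigma<\chi$ and an assignment $\mathcal F$ with the following properties.

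- For each $B\subseteq\chi$ of order type $\kappa$ and each $b:B\to\Upsilon\setminus\{0\}$, the set $\mathcal F(b)$ consists of fewer than $\Upsilon$ functions from $B$ to $\Upsilon$.
- Whenever $\theta<\chi$ and $x,b:\theta\to\Upsilon$ satisfy $x<b$, there is a colouring of $[\theta]^2$ with at most $\sigma$ colours such that
$$x\restriction B\in\mathcal F(b\restriction B)$$
for every homogeneous $B\subseteq\theta$ of order type $\kappa$.

The point is that the list of guesses for $x\restriction B$ depends only on $b\restriction B$.

**Lemma 4.4.** *Every regular $\Upsilon>\chi$ is predictable.*

*Proof.* Let $\sigma=\sigma_\Upsilon$. Call a function $b$ from a small set into $\Upsilon\setminus\{0\}$ *narrow* if one of the following holds:

- (a) the cofinalities of its values are bounded below $\chi$;
- (b) it is nonempty, all its values have cofinality greater than $\chi$, and $\prod b$ has a cofinal subset of size less than $\Upsilon$.

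Restrictions of narrow functions are narrow.

*Step 1. If $A$ is small and $b:A\to\Upsilon\setminus\{0\}$, then $A$ is a union of at most $\sigma$ sets on which $b$ is narrow.*

The coordinates with $\operatorname{cf}b(\xi)<\chi$ split into countably many sets of type (a). Let $\mathfrak a$ be the set of the remaining cofinalities, and assume that it is nonempty. Choose $\nu$ with $\sup\mathfrak a\le\nu<\Upsilon$ and a family $\mathcal R$ witnessing Fact 4.1 for $\nu$ and $\sigma$.

For $u\in\mathcal R$ define $h_u\in\prod\mathfrak a$ by $h_u(\tau)=\sup(u\cap\tau)$. Apply Fact 4.2 to these functions to obtain $y$, and put $\mathfrak b_u=\{\tau\in\mathfrak a:y(\tau)\le h_u(\tau)\}$. The range of $y$ is a union of at most $\sigma$ sets $u\in\mathcal R$, and the corresponding sets $\mathfrak b_u$ cover $\mathfrak a$.

Since $|A|<\min\mathfrak a$, repetitions among the cofinalities do not increase the cofinality of the product. So $b$ is narrow on each set $\{\xi:\operatorname{cf}b(\xi)\in\mathfrak b_u\}$.

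*Step 2. We can assign to each narrow $b$ a set $\mathcal G(b)\subseteq\prod b$ of size less than $\Upsilon$ so that the following holds. If $A$ is small and $x<b$ are functions from $A$ to $\Upsilon$, there is $y$ with $x\le y<b$ such that $y\restriction B\in\mathcal G(b\restriction B)$ whenever $B\subseteq A$ and $b\restriction B$ is narrow.*

For $0<\beta<\Upsilon$ fix a cofinal set $N_\beta\subseteq\beta$ of size $\operatorname{cf}\beta$. For $b$ of type (a), put $\mathcal G(b)=\prod_\xi N_{b(\xi)}$, which is small. For $b$ of type (b), fix a cofinal set $\mathcal D(b)\subseteq\prod b$ of size less than $\Upsilon$. Let $\mathcal G(b)$ consist of the pointwise suprema of the nonempty members of $\mathcal R(\mathcal D(b))$.

Now let $x<b$ on $A$ be given. If $\operatorname{cf}b(\xi)<\chi$, choose $y(\xi)\in N_{b(\xi)}$ with $y(\xi)\ge x(\xi)$.

On the set $A'$ of remaining coordinates, construct a non-decreasing sequence $\langle y_\zeta:\zeta\le\sigma^+\rangle$. Start with $y_0=x\restriction A'$ and take suprema at limit stages. Given $y_\zeta$, for each nonempty $B\subseteq A'$ on which $b$ is narrow choose $d_{\zeta,B}\in\mathcal D(b\restriction B)$ with $d_{\zeta,B}\ge y_\zeta\restriction B$. Let $y_{\zeta+1}$ be the pointwise supremum of $y_\zeta$ and all the functions $d_{\zeta,B}$. Each supremum involves fewer than $\chi$ ordinals, so all these functions remain below $b$. Put $y\restriction A'=y_{\sigma^+}$.

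Fix such a set $B$. The set $\{d_{\zeta,B}:\zeta<\sigma^+\}$ is a union of at most $\sigma$ members of $\mathcal R(\mathcal D(b\restriction B))$. One of them contains $d_{\zeta,B}$ for cofinally many $\zeta$, and its supremum is $y\restriction B$. Hence $y\restriction B\in\mathcal G(b\restriction B)$. For restrictions of type (a), the conclusion is immediate.

*Step 3. Finite descent.*

Put $\mathcal G(b)=\emptyset$ if $b$ is not narrow. Let $\mathcal F(b)$ be the least set that contains $b$ and includes $\mathcal G(b')$ for each of its members $b'$. Since $\Upsilon$ is regular and uncountable, $|\mathcal F(b)|<\Upsilon$.

Given $x<b$ on $\theta<\chi$, put $A_0=\theta$ and $b_0=b$. Suppose that $x<b_n$ on $A_n$. Apply Step 2 on $A_n$, and call the resulting function $b_{n+1}$. Put
$$A_{n+1}=\{\xi\in A_n:x(\xi)<b_{n+1}(\xi)\}.$$
For each $\xi$ the values $b_n(\xi)$ strictly decrease, so there is $n(\xi)<\omega$ with $b_{n(\xi)}(\xi)=x(\xi)$.

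By Step 1, choose $p_n:A_n\to\sigma$ such that $b_n$ is narrow on each fibre of $p_n$. Put $p(\xi)=\langle p_k(\xi):k<n(\xi)\rangle$. Suppose that $p$ is constant on $B$, with a value of length $n$. Then $b_{k+1}\restriction B\in\mathcal G(b_k\restriction B)$ for all $k<n$. Hence
$$x\restriction B=b_n\restriction B\in\mathcal F(b\restriction B).$$

Finally, colour each pair $\xi<\eta$ by $p(\xi)$. This uses at most $\sigma$ colours, and $p$ is constant on every homogeneous set of order type $\kappa$. ∎

The induction in the next proof adapts the use of minimal representations in [13, §§1–3].

**Lemma 4.5.** *If $\kappa$ is uncountable, every cardinal $\Upsilon$ with $\operatorname{cf}\Upsilon>\chi$ is predictable.*

*Proof.* We argue by induction on $\Upsilon$. By Lemma 4.4 we may assume that $\Upsilon$ is singular.

Let $U$ be a proper $\aleph_1$-complete filter on a small set $I$. Two functions on $I$ are *$U$-different* if they differ at every point of some set in $U$. Call $y:I\to\Upsilon\setminus\{0\}$ *$U$-large* if, for every cardinal $\nu<\Upsilon$, the set $\prod y$ contains $\nu$ pairwise $U$-different functions. This property depends only on the cardinalities $|y(i)|$.

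*Case 1: there is no large function for any such $I$ and $U$.*

Put $\mathcal R_\beta=\mathcal R(\chi\times\beta)$. For $b$ with domain $B$ of order type $\kappa$, let
$$\mathcal F(b)=\{z\in{}^B\Upsilon:\ z\restriction(B\cap\eta)\in\mathcal R_{b(\eta)}\text{ for all }\eta\in B\}.$$
For distinct $z$, the functions $\eta\mapsto z\restriction(B\cap\eta)$ are different modulo the co-bounded filter on $B$. This filter is $\aleph_1$-complete because $\kappa$ is regular and uncountable. The function $\eta\mapsto|\mathcal R_{b(\eta)}|$ is not large, so $|\mathcal F(b)|<\Upsilon$.

Let $x<b$ on $\theta<\chi$ be given. For each $\eta<\theta$ write
$$x\restriction\{\xi<\eta:b(\xi)\le b(\eta)\}=\bigcup_{j<\sigma_\Upsilon}u_{\eta,j},\qquad u_{\eta,j}\in\mathcal R_{b(\eta)}.$$
If $\xi<\eta$ and $b(\xi)\le b(\eta)$, colour $\{\xi,\eta\}$ by the least $j$ with $(\xi,x(\xi))\in u_{\eta,j}$. Give all other pairs one extra colour.

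No infinite set is homogeneous in the extra colour. If $B$ has order type $\kappa$ and is homogeneous in colour $j$, then $x\restriction(B\cap\eta)\subseteq u_{\eta,j}$ for every $\eta\in B$. Hence $x\restriction B\in\mathcal F(b\restriction B)$.

*Case 2: some function is $U$-large.*

Fix such $I$ and $U$. The relation $<_U$ is well-founded, so we may choose a $<_U$-minimal large function $y$. Replacing $y(i)$ by $|y(i)|$, we may assume that its values are cardinals.

Using the induction hypothesis, partition $I$ into countably many pieces such that, on each piece, one of the following holds for a fixed $n$:

- (i) $y(i)\le\chi_n$;
- (ii) $y(i)\ge\chi$ and $\operatorname{cf}y(i)\le\chi_n$;
- (iii) $\operatorname{cf}y(i)>\chi$, and $y(i)$ is predictable with at most $\chi_n$ colours.

The restriction of $y$ to a $U$-positive piece is large for the restricted filter. So pieces of type (i) are null.

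There is a positive piece on which no function below $y$ is large for the restricted filter. Otherwise choose such a function on every positive piece, and glue these functions together, using the value $1$ on null pieces. For each $\nu<\Upsilon$, the witnessing families can be glued in the same way. By $\aleph_1$-completeness we obtain a large function $<_U y$, contradicting minimality.

Restrict $I$, $U$ and $y$ to this piece. Now $y$ is large, its values are infinite cardinals, and
$$\text{no function }z<y\text{ is large.}\tag{4.1}$$

**Claim.** *For each $0<\beta<\Upsilon$ there are $z_\beta<y$ and pairwise $U$-different functions $f_{\beta,\alpha}<z_\beta$, for $\alpha<\beta$.*

Let $\nu=|\beta|+\chi$. Since $\nu^{++}<\Upsilon$, there is a pairwise $U$-different family $\mathcal H\subseteq\prod y$ of size $\nu^{++}$. It suffices to find $f\in\mathcal H$ such that more than $\nu$ members of $\mathcal H$ are $\le f$. We can then take $z_\beta=f+1$.

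If there is no such $f$, the free set theorem gives $\nu^{++}$ pairwise $\le$-incomparable members of $\mathcal H$. Well-order them, and colour each pair by a coordinate at which the earlier function is larger. Since $I$ is small, the Erdős–Rado theorem gives an infinite homogeneous set. This yields an infinite descending sequence of ordinals, and the claim follows.

Our piece is not of type (ii). Otherwise $\prod y$ would have a small cofinal subset. Since $\operatorname{cf}\Upsilon>\chi$, one member of that subset would dominate $z_\beta$ for cofinally many $\beta<\Upsilon$. It would then be large, contradicting (4.1).

So the piece has type (iii). Let $\mathcal F_i$ witness that $y(i)$ is predictable with at most $\chi_n$ colours. For functions $x<b$ into $\Upsilon$, and for $i\in I$, define
$$b^i(\xi)=z_{b(\xi)}(i),\qquad x^i(\xi)=f_{b(\xi),x(\xi)}(i).$$
Then $x^i<b^i$, and both functions take values in $y(i)$. For $b$ with domain of order type $\kappa$, put
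$$\mathcal F(b)=\{x<b:\ x^i\in\mathcal F_i(b^i)\text{ for all }i\in I\}.$$

For distinct $x\in\mathcal F(b)$, the functions $i\mapsto x^i$ are $U$-different. The function $i\mapsto|\mathcal F_i(b^i)|+1$ is below $y$. Hence $|\mathcal F(b)|<\Upsilon$ by (4.1).

Finally, let $x<b$ on $\theta<\chi$ be given. For each $i$, take the colouring that predictability of $y(i)$ supplies for $x^i<b^i$. The product of these colourings has at most $\chi_n^{|I|}<\chi$ colours and is as required. ∎

## 5. Proofs of Theorems C and D

Theorem A converts predictability into guessing at points of cofinality $\kappa$.

**Lemma 5.1.** *Let $\Upsilon$ be predictable and let $\lambda=\operatorname{cf}\Upsilon$. There are a regular $\theta\in(\kappa,\chi)$, a sequence $\vec C$ as in Theorem A, and sets $\mathcal K_\delta$ for*
$$\delta\in S^*=\{\delta<\lambda:\operatorname{cf}(\operatorname{otp}C_\delta)=\kappa\}\subseteq E^\lambda_\kappa$$
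*such that:*

1. *$\mathcal K_\delta$ consists of fewer than $\Upsilon$ functions from cofinal subsets of $C_\delta$ to $\Upsilon$;*
2. *for every $g:\lambda\to\Upsilon$ and every club $D$, there is $\delta\in S^*$ such that $C_\delta\subseteq D$ and $g$ extends a member of $\mathcal K_\delta$.*

*Proof.* Let $\sigma\ge\kappa$ and $\mathcal F$ witness predictability, and put $\theta=(2^\sigma)^+$. Since $\theta^+<\chi<\lambda$, Theorem A supplies $\vec C$. Fix an increasing cofinal function $h:\lambda\to\Upsilon\setminus\{0\}$.

For $\delta\in S^*$, enumerate $C_\delta$ increasingly as $\langle c_\xi:\xi<\tau\rangle$ and put $b_\delta(\xi)=h(c_{\xi+1})$. Let $\mathcal K_\delta$ consist of all functions
$$\{(c_\xi,z(\xi)):\xi\in B\},$$
where $B$ is cofinal in $\tau$ of order type $\kappa$ and $z\in\mathcal F(b_\delta\restriction B)$. Since $2^\theta<\operatorname{cf}\Upsilon$, clause (1) holds.

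Given $g$ and $D$, shrink $D$ so that $g[\alpha]\subseteq h(\alpha)$ for all $\alpha\in D$. Choose $C_\gamma\subseteq D$ of order type $\theta$, with increasing enumeration $\langle c_\xi:\xi<\theta\rangle$. Apply predictability to
$$x(\xi)=g(c_\xi)<b(\xi)=h(c_{\xi+1}).$$
By the Erdős–Rado theorem, the resulting colouring has a homogeneous set $B$ of order type $\kappa$. Put $\tau=\sup B<\theta$ and $\delta=c_\tau$. Then $C_\delta=C_\gamma\cap\delta$, so $\delta\in S^*$ and $b_\delta=b\restriction\tau$. Hence $g\restriction\{c_\xi:\xi\in B\}\in\mathcal K_\delta$. ∎

**Proposition 5.2.** *Let $\Upsilon$ be predictable, with $\Upsilon^{<\chi}=\Upsilon$. Let $\lambda=\operatorname{cf}\Upsilon$, or let $\lambda>(\operatorname{cf}\Upsilon)^+$ be regular. There are a coherent $\kappa$-ladder system $\langle L_\delta:\delta\in S\rangle$ on $\lambda$ and sets $\mathcal W_\delta\subseteq{}^{L_\delta}\Upsilon$ of size less than $\Upsilon$ with the following property. For every $f:\lambda\to\Upsilon$ and every club $D$, some $\delta\in S$ satisfies $L_\delta\subseteq D$ and $f\restriction L_\delta\in\mathcal W_\delta$.*

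*Proof.* First let $\lambda=\operatorname{cf}\Upsilon$, and take $\theta$, $\vec C$ and the sets $\mathcal K_\delta$ from Lemma 5.1. Let $\langle w_\beta:\beta<\Upsilon\rangle$ enumerate the partial functions from $\lambda$ to $\Upsilon$ of size at most $\theta$. Put
$$\mathcal W'_\delta={}^{C_\delta}\Upsilon\cap\Big\{\bigcup_{\alpha\in\operatorname{dom}k}w_{k(\alpha)}:k\in\mathcal K_\delta\Big\}.$$
Given $f$ and $D$, apply Lemma 5.1 to a function $g$ with $w_{g(\alpha)}=f\restriction C_\alpha$. By coherence, we obtain $\delta\in S^*$ with
$$C_\delta\subseteq D\quad\text{and}\quad f\restriction C_\delta\in\mathcal W'_\delta.\tag{5.1}$$

Next we fix the order type of $C_\delta$. Choose maps $q_\tau:\Upsilon\to\Upsilon$ for $\tau<\theta$ such that $\beta\mapsto\langle q_\tau(\beta):\tau<\theta\rangle$ maps onto ${}^\theta\Upsilon$. When $\delta\in S^*$ and $\operatorname{otp}C_\delta=\tau$, put $\mathcal W''_\delta=\{q_\tau\circ w:w\in\mathcal W'_\delta\}$.

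There is $\tau\in E^\theta_\kappa$ such that, for all $f$ and $D$, some $\delta$ with $\operatorname{otp}C_\delta=\tau$ satisfies $C_\delta\subseteq D$ and $f\restriction C_\delta\in\mathcal W''_\delta$. Otherwise choose a counterexample $(f_\tau,D_\tau)$ for each $\tau\in E^\theta_\kappa$. Take $f$ with $q_\tau\circ f=f_\tau$ for all these $\tau$. Then $f$ and $\bigcap_\tau D_\tau$ contradict (5.1).

Fix this $\tau$ and a club $e\subseteq\tau$ of order type $\kappa$. Put
$$S=\{\delta:\operatorname{otp}C_\delta=\tau\},\qquad L_\delta=\{\alpha\in C_\delta:\operatorname{otp}C_\alpha\in e\},$$
and let $\mathcal W_\delta=\{w\restriction L_\delta:w\in\mathcal W''_\delta\}$. Coherence follows from that of $\vec C$. The set $S$ is stationary because $L_\delta\subseteq D$ implies $\delta\in D$.

Now let $\lambda_0=\operatorname{cf}\Upsilon$ and $\lambda>\lambda_0^+$. Let $S^0$, $\vec L^0$ and $\vec{\mathcal W}^0$ be the objects just constructed on $\lambda_0$. Apply Theorem A on $\lambda$, with $\lambda_0$ in place of $\theta$, to obtain a new sequence $\vec C$. Let $\pi_\delta$ be the increasing enumeration of $C_\delta$.

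Put $S=\{\delta<\lambda:\operatorname{otp}C_\delta\in S^0\}$. For $\delta\in S$ and $\varepsilon=\operatorname{otp}C_\delta$, put
$$L_\delta=\pi_\delta[L^0_\varepsilon],\qquad \mathcal W_\delta=\{w\circ(\pi_\delta^{-1}\restriction L_\delta):w\in\mathcal W^0_\varepsilon\}.$$
These ladders cohere because $\vec C$ and $\vec L^0$ do.

Given $f$ and $D$, choose $C_\gamma\subseteq D$ of order type $\lambda_0$. Choose $\varepsilon\in S^0$ such that $(f\circ\pi_\gamma)\restriction L^0_\varepsilon\in\mathcal W^0_\varepsilon$. Then $\delta=\pi_\gamma(\varepsilon)$ satisfies $\pi_\delta=\pi_\gamma\restriction\varepsilon$, and is as required. ∎

**Proof of Theorem D.** By Lemma 4.4, $\Upsilon=\lambda$ is predictable. Part (1) follows from Proposition 5.2.

For part (2), enumerate the bounded subsets of $\lambda$ as $\langle Z_\beta:\beta<\lambda\rangle$. For $\delta\in S^*$ put
$$\mathcal P_\delta=\Big\{\delta\cap\bigcup_{\alpha\in\operatorname{dom}k}Z_{k(\alpha)}:k\in\mathcal K_\delta\Big\},$$
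and put $\mathcal P_\delta=\emptyset$ otherwise. Given $Z\subseteq\lambda$, apply Lemma 5.1 to a function $g$ with $Z_{g(\alpha)}=Z\cap\alpha$. ∎

The remaining argument is Shelah's [12]; see also the exposition in [2].

**Lemma 5.3.** *Let $\partial$ be infinite with $\beth_\omega(\partial)\le\mu$. If $X\subseteq{}^\mu\partial$ and $|X|<2^\mu$, then some $y\in{}^\mu\partial$ agrees with each member of $X$ at some coordinate.*

*Proof.* Take $\sigma$ and $\mathcal R$ from Fact 4.1 for $\chi'=\beth_\omega(\partial)$ and $\nu=\mu$. There are exactly $\mu$ pairs $(u,\varphi)$ with $u\in\mathcal R$ and $\varphi:\mathcal P(u)\to\partial$. Use these pairs as the coordinates. For $a\subseteq\mu$ define $y_a(u,\varphi)=\varphi(a\cap u)$.

We claim that each $x$ is everywhere different from $y_a$ for at most $\partial^\sigma$ sets $a$. Otherwise let $\mathcal A$ consist of $(\partial^\sigma)^+$ such sets. Choose $w\subseteq\mu$ of size less than $\chi'$ on which the members of $\mathcal A$ have distinct traces. Write $w$ as a union of at most $\sigma$ members of $\mathcal R$.

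On one of these members, say $u$, there are at least $\partial$ traces, since otherwise $|\mathcal A|\le\partial^\sigma$. Choose $\varphi$ mapping these traces onto $\partial$. Then $y_a(u,\varphi)=x(u,\varphi)$ for some $a\in\mathcal A$, a contradiction.

Since $|X|\cdot\partial^\sigma<2^\mu$, some $y_a$ is as required. ∎

**Proof of Theorem C.** Let $\Upsilon=2^\mu$. Then $\operatorname{cf}\Upsilon>\mu\ge\chi$ and $\Upsilon^\mu=\Upsilon$. By Lemma 4.4 or Lemma 4.5, $\Upsilon$ is predictable. Take $S$, $\vec L$ and $\vec{\mathcal W}$ from Proposition 5.2.

Choose maps $q_\varepsilon:\Upsilon\to\Upsilon$ for $\varepsilon<\mu$ such that $\beta\mapsto\langle q_\varepsilon(\beta):\varepsilon<\mu\rangle$ maps onto ${}^\mu\Upsilon$. Let $\partial$ and $\langle F_\delta:\delta\in S\rangle$ be given. By Lemma 5.3, for each $\delta\in S$ there is $y_\delta\in{}^\mu\partial$ that agrees somewhere with each of the sequences
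$$\langle F_\delta(q_\varepsilon\circ w):\varepsilon<\mu\rangle,\qquad w\in\mathcal W_\delta.$$
Put $c_\varepsilon(\delta)=y_\delta(\varepsilon)$. We show that one of the functions $c_\varepsilon$ is as required.

If not, choose a counterexample $(f_\varepsilon,D_\varepsilon)$ for each $\varepsilon<\mu$. Choose $f$ with $q_\varepsilon\circ f=f_\varepsilon$ for all $\varepsilon$. Since $\mu<\lambda$, the set $D=\bigcap_{\varepsilon<\mu}D_\varepsilon$ is club.

Take $\delta\in S$ with $L_\delta\subseteq D$ and $f\restriction L_\delta\in\mathcal W_\delta$. By the choice of $y_\delta$, there is $\varepsilon<\mu$ such that
$$F_\delta(f_\varepsilon\restriction L_\delta)=c_\varepsilon(\delta).$$
This contradicts the choice of $(f_\varepsilon,D_\varepsilon)$. ∎

## 6. What is not settled here

Theorem C omits the case in which $\kappa=\omega$ and $2^\mu$ is singular. Its proof still applies if $\nu^{\aleph_0}<2^\mu$ for all $\nu<2^\mu$, since $\mathcal F(b)=\prod b$ then witnesses predictability. I do not know whether the theorem holds in the remaining case.

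The conjecture of [13] that the revised GCH itself has only finitely many exceptional cofinalities is also not settled here. Theorems A–D do not depend on it.
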